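\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\def\R{\mathbb R}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\ii{\mathrm i}
\def\law{\mathcal L}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Ergodic geodesic flows in $C^1$ topology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On every closed connected manifold of dimension at least two, a $C^1$-generic Riemannian metric has an ergodic, and even weakly mixing, geodesic flow, and a sequence of closed geodesics which equidistributes in the unit tangent bundle. This remains true within each smooth conformal class, and in the $C^{1,\alpha}$ topology for $\alpha<1/2$.
\end{abstract}

\section{Introduction}

A closing lemma controls one orbit of a dynamical system by a small perturbation. For conservative systems, the ergodic hypothesis raises the more demanding question of controlling almost all orbits at once.\\

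\noindent{\bf $C^r$-Ergodicity Problem for conservative maps.} Is a $C^r$-generic volume-preserving transformation of a compact connected manifold ergodic?\\

The case $r=0$ was settled in 1941 \cite{ou}.

\begin{theorem}[Oxtoby--Ulam]
A generic volume-preserving homeomorphism of a compact connected manifold of dimension at least two is ergodic.
\end{theorem}

Katok and Stepin \cite{ks} improved ergodicity to weak mixing. For large $r$ the answer is negative because of KAM theory; see \cite{mm} for Hamiltonian systems. For $r=1$, generic transitivity was proved by Bonatti and Crovisier \cite{bc}, and generic ergodicity in the presence of positive entropy by Avila, Crovisier and Wilkinson \cite{acw}. All these positive results use perturbations supported in small regions of the phase space. No such perturbation is available in the following problem, since changing a metric near a point affects the geodesics through that point in every direction.\\

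\noindent{\bf $C^r$-Ergodicity Problem for geodesic flows.} Is the geodesic flow of a $C^r$-generic Riemannian metric on a compact connected manifold ergodic with respect to the Liouville measure?\\

The classical examples of ergodic geodesic flows come from special metrics: negatively curved ones \cite{anosov}, and those constructed on the two-sphere \cite{donnay}, on three-manifolds \cite{kb} and on products with low-dimensional factors \cite{bg}. Products of spheres were added to this list recently by Burns, Gedeon and Ruan \cite{bgr}, to whom we refer for the history of the existence question. The closest predecessor of our work is the following closing lemma \cite{rifford}.

\begin{theorem}[Rifford]\label{THMrif}
Let $g$ be a smooth metric on a compact manifold, $v$ a unit vector and $\epsilon>0$. There is a smooth function $f$ with $\|f\|_{C^1}<\epsilon$ such that the geodesic flow of $e^fg$ has a periodic orbit passing within $\epsilon$ of $v$.
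\end{theorem}

Bessa and Torres \cite{bt} deduced from it the generic density of periodic orbits among continuous geodesic flows. On surfaces, Irie \cite{irie} proved that the closed geodesics of a $C^\infty$-generic metric are dense in the surface. Rifford's perturbation bends one geodesic arc while sparing finitely many others, so it gives no control on typical orbits. Our purpose is to solve the Ergodicity Problem for geodesic flows in the same topology, and in somewhat finer ones.

Throughout, $M$ is a smooth compact connected manifold without boundary, of dimension $n\geq2$. The unit tangent bundles of all metrics are identified by rescaling with a single manifold $UM$. The geodesic vector field of a $C^1$ metric is merely continuous. We call the metric \emph{deterministic} if exactly one integral curve passes through each point of $UM$. For $\alpha\in[0,1)$, let $\mathcal F^\alpha$ be the closure of $C^\infty(M)$ in $C^{1,\alpha}(M)$, and let $\mathcal M^\alpha$ be the set of metrics which are $C^{1,\alpha}$ limits of smooth ones. For $\alpha=0$ these are the spaces of all $C^1$ functions and of all $C^1$ metrics.

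\begin{theorem}\label{THM}
Let $g$ be a smooth metric on $M$ and $\alpha\in[0,1/2)$. For every $f$ in a dense $G_\delta$ subset of $\mathcal F^\alpha$, the metric $e^fg$ has the following properties:
\begin{itemize}
\item[(i)] it is deterministic, and its geodesic flow preserves the Liouville measure;
\item[(ii)] the geodesic flow is weakly mixing, hence ergodic, for that measure;
\item[(iii)] the normalized Liouville measure is a weak limit of invariant probability measures, each carried by a single periodic orbit.
\end{itemize}
The same properties hold for every metric in a dense $G_\delta$ subset of $\mathcal M^\alpha$.
\end{theorem}

In particular, almost every geodesic of a generic metric is dense in $UM$. The proof uses only smooth perturbations, and it shows that a single closed geodesic can serve in Theorem \ref{THMrif} for all vectors $v$.

\begin{corollary}\label{COR}
Let $g$ be smooth, $\alpha<1/2$ and $\epsilon>0$. There is a smooth $f$ with $\|f\|_{C^{1,\alpha}}<\epsilon$ such that the geodesic flow of $e^fg$ has a periodic orbit which is $\epsilon$-dense in $UM$.
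\end{corollary}

Ergodicity is unaffected by a change of time. So the Maupertuis principle, with $f=\log(2(E-V))$, turns Theorem \ref{THM} into a statement about Newton's equations.

\begin{corollary}
Let $g$ be smooth, $\alpha<1/2$ and $E\in\R$. For a generic $V\in\mathcal F^\alpha$ with $\max V<E$, the Hamiltonian $\frac12|p|^2+V(x)$ has a well-defined and ergodic flow on the energy level $E$.
\end{corollary}

Here is the idea of the proof. A conformal factor of amplitude $\rho^{1+\beta}$, oscillating with wavelength $\rho$ across a family of convex hypersurfaces, deflects a geodesic at the place where it is tangent to the family. The deflection has size $\rho^{\beta+1/2}$, which exceeds the wavelength when $\beta<1/2$. Such a \emph{lens}, placed between two sources of noise, therefore acts as a source of larger noise. By nesting finitely many lenses, we amplify a minute random perturbation which is chosen independently in tiny cells of $M$. The amplified noise prevents a typical geodesic from meeting the same cell twice during a very long time. During that time the geodesic behaves like a Markov chain, and it equidistributes.

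Several ingredients have classical counterparts. The lens is an instance of scattering on a resonance \cite{neishtadt,dolgopyat}. Comparing a frozen random medium with a Markov process by excluding recollisions goes back to Gallavotti \cite{gallavotti}; see also \cite{kp}. A hierarchy of oscillations which enhances a small noise appears, in a different form, in the work of Armstrong and Vicol \cite{av}. Assertion (i) is the generic uniqueness argument of Orlicz \cite{orlicz}.

The inequality $\beta<1/2$ is essential to the method, and we prove nothing for $\alpha\geq1/2$. In particular, we do not settle the $C^2$ closing conjecture of \cite{rifford}, and we do not claim that the ergodic metrics of Theorem \ref{THM} can be taken smooth.\\

\noindent In Section \ref{Sbox} we construct the random perturbation in one box. Section \ref{Sproof} contains the proofs of Theorem \ref{THM} and Corollary \ref{COR}. Two technical lemmas are proved in the appendix.\\

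\noindent Notations: We set $m=n-1$, $d=2m$ and $g_f=e^fg$. The geodesic flow of $g_f$ on $UM$ is $\phi^f_t$, and its Liouville probability measure is $\mu_f$. We write $|E|$ for Lebesgue measure, $\law(X)$ for the law of $X$, and $\|\pi-\pi'\|=\sup_E|\pi(E)-\pi'(E)|$ for the distance between two probability measures. Two laws can be coupled so that the variables differ with probability equal to this distance. Our constructions depend on a small parameter $\delta$ and on a random parameter $\omega$. Positive constants $c,C$ depend on neither, and $o(\cdot)$ refers to $\delta\to0$, uniformly in $\omega$.

\section{Scattering geodesics in a box}\label{Sbox}

\subsection{Statement of the result}

Let $g$ be smooth. Consider a chart $(t,y)\in\R\times\R^m$ in which $g=dt^2+g_t$, and let $|p|_{t,y}$ be the dual norm of $g_t$. A \emph{box} is a subset $B=[0,b]\times\overline D$ of such a chart, where $D$ is an open ball, together with an open ball $\Sigma\subset\R^d$ and a larger concentric closed ball $\Sigma'$, satisfying:
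\begin{itemize}
\item[(A)] For every $\zeta=(y,p)\in\Sigma'$ we have $y\in D$ and $|p|_{0,y}<1$. The geodesic issued from $(0,y)$ with covector $(1-|p|^2_{0,y})^{1/2}dt+p\,dy$ reaches the level $t=b$ inside $[0,b]\times D$, transversally to the levels of $t$, and its length is less than the injectivity radius.
\end{itemize}
Let $\Psi_t(\zeta)$ be the value of $(y,p)$ on this geodesic at level $t$, and let $Y(t,\zeta)$ be its $y$-component. If a unit speed geodesic of $g_f$ has data $(y,p)$ at level $t$, we call $\Psi_t^{-1}(y,p)$ its \emph{label} at that level. The label is constant outside the support of $f$.

Parametrized by $t$, the geodesics of $g_f$ solve Hamilton's equations for
\begin{equation}\label{ham}
H_f(t,y,p)=-\bigl(e^{f(t,y)}-|p|^2_{t,y}\bigr)^{1/2}.
\end{equation}
Hence the map which sends the label at one level to the label at another is injective and preserves Lebesgue measure.

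\begin{proposition}\label{PROPbox}
Let $B$ be a box, $\alpha\in[0,1/2)$ and $K\geq1$. There are a compact subset $B'$ of the interior of $B$ and constants $c_0,C>0$ with the following property. For every small $\delta>0$ there are:
\begin{itemize}
\item numbers $r>0$ and $\Lambda\geq1$, depending only on $\delta,\alpha,K,n$, with $\Lambda^2r\leq\delta^K$;
\item at most $Cr^{-m}$ disjoint compact sets $Q\subset B'$ of diameter at most $Cr$, called \emph{cells};
\item a function $\mathcal E:\Sigma\to[0,1]$ with $\int_\Sigma\mathcal E\leq C\delta^K$;
\item a random smooth function $f_\omega=f_*+\sum_Q\langle\omega_Q,b_Q\rangle$, where $f_*$ is supported in $B'$, $b_Q$ is supported in $Q$, and the $\omega_Q\in[-1,1]^m$ are independent.
\end{itemize}
If $G_\omega(\zeta)$ denotes the exit label of the geodesic of $g_{f_\omega}$ which enters $B$ with label $\zeta$, then for all $\zeta,\zeta'\in\Sigma$:
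\begin{itemize}
\item[(i)] $\|f_\omega\|_{C^{1,\alpha}}=o(1)$, $\|f_\omega\|_{C^0}=o(\delta)$, and the label stays within $C\delta$ of $\zeta$ during the crossing;
\item[(ii)] $\P(|G_\omega(\zeta)-\zeta|\leq c_0\delta)\geq 1/C-\mathcal E(\zeta)$, and if $|\zeta-\zeta'|\leq c_0\delta$ then
$$\|\law(G_\omega(\zeta))-\law(G_\omega(\zeta'))\|\leq 1/2+\mathcal E(\zeta)+\mathcal E(\zeta');$$
\item[(iii)] $\P(G_\omega(\zeta)\in E)\leq C\Lambda|E|+\mathcal E(\zeta)$ for every Borel set $E\subset\R^d$;
\item[(iv)] if $|\zeta^+-\zeta|\leq2c_0\delta$, there are a union $Z(\zeta,\zeta^+)\subset B'$ of at most $C$ balls of radius $Cr$, whose centers are Borel functions of $(\zeta,\zeta^+)$, and a smooth $f'$ supported in it with $\|f'\|_{C^2}\leq Cr$, such that the geodesic of $g_{f_*+f'}$ entering with label $\zeta$ exits with label $\zeta^+$, and every cell it meets lies in $Z(\zeta,\zeta^+)$.
\end{itemize}
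The constant $c_0$ may be decreased at the cost of increasing $C$.
\end{proposition}

All labels that occur in the proof are within $O(\delta)$ of $\Sigma$, and all estimates are uniform on compact subsets of the interior of $\Sigma'$.

\subsection{Lenses}

Fix $\beta\in(\alpha,1/2)$, and a function $\chi_D\in C_c^\infty(D)$ equal to $1$ near $Y([0,b]\times\Sigma')$. For $f$ small in $C^1$, Hamilton's equations for \eqref{ham} show that the label evolves by
\begin{equation}\label{label}
\dot\zeta=A(t,\zeta)\nabla_yf+f\,R(t,\zeta,f,\nabla_yf).
\end{equation}
Here $f$ and $\nabla_yf$ are evaluated at $(t,Y(t,\zeta))$, the function $R$ is smooth, and
$$A(t,\zeta)v=\tfrac12\bigl(1-|p|^2_{t,y}\bigr)^{-1/2}\,D\Psi_t(\zeta)^{-1}(0,v),\qquad (y,p)=\Psi_t(\zeta).$$
The $d\times m$ matrix $A(t,\zeta)$ is injective, and its range is the kernel of $\partial_\zeta Y(t,\zeta)$. By (A) there are no conjugate points, so
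\begin{equation}\label{invertible}
\bigl(A(t',\zeta),A(t'',\zeta)\bigr)\in GL_d(\R)\qquad\text{whenever }t'\neq t''.
\end{equation}

Let $J\Subset(0,b)$ be an open interval with midpoint $t_0$, let $\chi\in C_c^\infty(J)$ be equal to $1$ near $t_0$, and let $l\in\{1,\dots,m\}$. Set
$$S(t,y)=y_l+\Gamma(t-t_0)^2,\qquad\sigma(t,\zeta)=S(t,Y(t,\zeta)).$$
We fix $\Gamma$ so large that, for all $\zeta\in\Sigma'$, we have $\partial_t^2\sigma\geq2$ on $J$, and $\sigma(\cdot,\zeta)$ has a critical point $t_*=t_*(\zeta)$ in the interior of $\{\chi=1\}$. Define smooth functions
$$\Theta(\zeta)=\sigma(t_*,\zeta),\qquad w(\zeta)=-\Bigl(\frac{2\pi}{\partial_t^2\sigma(t_*,\zeta)}\Bigr)^{1/2}A(t_*,\zeta)e_l .$$
The \emph{lens} on $J$ of direction $l$ and \emph{strength} $s=\rho^{\beta+1/2}$ is the function
$$f(t,y)=\rho^{1+\beta}\chi(t)\chi_D(y)\cos\bigl(S(t,y)/\rho\bigr).$$
It satisfies $\|f\|_{C^{1,\alpha}}\leq C\rho^{\beta-\alpha}$ and $\|f\|_{C^0}\leq Cs\rho^{1/2}$. The next lemma is proved in Appendix \ref{Alens}.

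\begin{lemma}\label{LEMlens}
For small $\rho$, a geodesic which enters the lens with label $\zeta$ keeps its label within $Cs$ of $\zeta$, and exits with label
$$\zeta+s\,w(\zeta)\sin\bigl(\Theta(\zeta)/\rho+\pi/4\bigr)+O(s\rho^{\beta/3}).$$
\end{lemma}

Define $\kappa$ by $2\kappa=\min\{\beta/3,(1-2\beta)/(1+2\beta)\}$. It is positive because $0<\beta<1/2$, and
\begin{equation}\label{kappa}
\max\{\rho,\ s^2,\ s\rho^{\beta/3}\}\leq s^{1+2\kappa}.
\end{equation}
Since $\nabla\Theta(\zeta)=\nabla_\zeta Y_l(t_*,\zeta)\neq0$, we may set $u=\nabla\Theta/|\nabla\Theta|^2$. If $|z-\zeta|\leq Cs$ and $U\in[0,2\pi]$, then $\Theta(z+\rho Uu(\zeta))/\rho=\Theta(z)/\rho+U+O(s)$. So the lens maps
\begin{equation}\label{phase}
z+\rho Uu(\zeta)\ \longmapsto\ z+s\,w(\zeta)\sin\bigl(\Theta(z)/\rho+\pi/4+U\bigr)+O(s^{1+2\kappa}).
\end{equation}

\subsection{Random slabs}\label{Sslabs}

The \emph{arcsine law} is the law of $\sin\vartheta$, with $\vartheta$ uniform modulo $2\pi$. From now on, $\xi$ is a random vector of $[-1,1]^d$ with independent arcsine coordinates. Its density is $q(x)=\pi^{-d}\prod_i(1-x_i^2)^{-1/2}$.

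\begin{lemma}\label{LEMarcsine}
If $\Phi:[-1,1]^d\to\R^d$ satisfies $\|\Phi-Id\|_{C^1}\leq\eta$, then $\|\law(\Phi(\xi))-\law(\xi)\|\leq C\eta^{1/3}$.
\end{lemma}

\begin{proof}
We may assume that $\eta$ is small, so that $\Phi$ is injective. The cube $\{\max_i|x_i|\leq1-\eta^{2/3}\}$ has probability at least $1-C\eta^{1/3}$, and on it $q(\Phi(x))\det D\Phi(x)\geq(1-C\eta^{1/3})q(x)$. Changing variables gives $\P(\xi\in E)\geq\P(\Phi(\xi)\in E)-C\eta^{1/3}$ for every $E$.
\end{proof}

In particular, for $W,W'$ in a compact subset of $GL_d(\R)$ and $s>0$,
\begin{equation}\label{shift}
\|\law(z+sW\xi)-\law(z'+sW'\xi)\|\leq C\bigl(|z-z'|/s+|W-W'|\bigr)^{1/3}.
\end{equation}

Fix $\chi_0\in C_c^\infty(-1,1)$ with integral $1$. Tile $\R^m$ by cubes of side $r$, and keep those which meet the support of $\chi_D$. For such a cube $T$, with center $y_T$, choose a smooth $\chi_T$ supported in the interior of $T$, equal to $1$ at the points of $T$ at distance at least $r^2$ from $\partial T$, and with $|D^i\chi_T|\leq Cr^{-2i}$ for $i\leq2$. The \emph{random slab} at level $\bar t$ is $\sum_Q\langle\omega_Q,b_Q\rangle$, where
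$$Q=[\bar t-r^3,\bar t+r^3]\times\operatorname{Supp}\chi_T,\qquad b_Q(t,y)=r^7\chi_0\Bigl(\frac{t-\bar t}{r^3}\Bigr)\chi_T(y)(y-y_T),$$
and all coordinates of all the $\omega_Q$ are independent arcsine variables. Its $C^2$ norm is $O(r^2)$. By \eqref{label}, it moves labels by $O(r^9)$.

Consider two independent slabs at fixed levels $t'<t''$, and let $W(\zeta)$ be the matrix \eqref{invertible}. Call $\zeta$ \emph{regular} if $Y(t',\zeta)$ and $Y(t'',\zeta)$ are at distance at least $2r^2$ from the boundaries of the cubes. Since $\Psi_t$ preserves measure, the irregular labels have measure $O(r)$.

A geodesic with regular entrance label $\zeta$ meets one cell of each slab, and it stays in the region where $\chi_T=1$. There, the right-hand side of \eqref{label} has derivative $O(r^7)$ with respect to the label. Its derivative with respect to $\omega_Q$ is $r^7\chi_0((t-\bar t)/r^3)(A(\bar t,\zeta)+O(r))$. Let $\xi$ be the pair of variables of the two cells. Integrating the variational equation over the two intervals of length $2r^3$, we find that the exit label is
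\begin{equation}\label{base}
\zeta+r^{10}W(\zeta)\Phi(\xi),\qquad\text{where }\|\Phi-Id\|_{C^1([-1,1]^d)}\leq Cr.
\end{equation}

\subsection{Nesting the lenses}

Set $\delta_j=\delta^{(1+\kappa)^j}$. Fix $k_0$ with $(1+\kappa)^{k_0}\kappa/3\geq K$, and put $\Lambda=\delta_{k_0}^{-2d}$. Then fix $k>k_0$ such that $r=\delta_k^{1/10}$ satisfies $\Lambda^2r^{1/3}\leq\delta^K$. The integers $k_0$ and $k$ do not depend on $\delta$.

We define a \emph{device of level $j$} on an open interval $I\Subset(0,b)$, together with a smooth map $W:\Sigma'\to GL_d(\R)$, by downward induction on $j$. Fix $t'<t''$ in $I$.

If $j=k$, the device consists of random slabs at $t'$ and $t''$, and $W$ is the matrix \eqref{invertible}.

If $j<k$, choose disjoint subintervals
$$I_0<J_1<I_1<\dots<J_d<I_d$$
of $I$, with $J_1,\dots,J_m$ close to $t'$ and $J_{m+1},\dots,J_d$ close to $t''$. On the $I_i$ put independent devices of level $j+1$, with matrices $W_i$. On $J_i$ put a lens of strength $\delta_j$ and direction $l\equiv i$ modulo $m$, with associated functions $\Theta_i,w_i,u_i$. Set $W=(w_1,\dots,w_d)$. By \eqref{invertible}, $W$ is invertible on $\Sigma'$ if the $J_i$ are close enough to $t'$ and $t''$.

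None of the intervals depends on $\delta$, and a device contains a bounded number of lenses and slabs.

\begin{lemma}\label{LEMcascade}
Let $G$ be the random map which sends the entrance label of a device of level $j$ to its exit label. There is a function $\mathcal E_0\geq0$ with $\int_\Sigma\mathcal E_0\leq Cr^{1/3}$ such that
$$\|\law(G(\zeta))-\law(\zeta+\delta_jW(\zeta)\xi)\|\leq C\delta_j^{\kappa/3}+\mathcal E_0(\zeta)\qquad\forall\zeta\in\Sigma.$$
\end{lemma}

\begin{proof}
Consider the \emph{ideal model}, in which each device of level $k$ is replaced by the exact random map $z\mapsto z+\delta_kW(z)\xi$, with its own matrix and its own independent $\xi$. By \eqref{base} and Lemma \ref{LEMarcsine}, the true and ideal models can be coupled so that they differ with probability at most
$$\mathcal E_0(\zeta)=Cr^{1/3}+\P(\text{the geodesic enters a device of level $k$ with an irregular label}).$$
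For each $\omega$ the maps between levels preserve measure, so $\int_\Sigma\mathcal E_0\leq Cr^{1/3}$.

It remains to prove the bound $C\delta_j^{\kappa/3}$ in the ideal model, uniformly for $\zeta$ in compact subsets of the interior of $\Sigma'$. This is trivial for $j=k$. Assume it for $j+1$, and fix $\zeta$. We construct independent variables $X_0,\vartheta_1,X_1,\dots,\vartheta_d,X_d$, where $X_i$ has the law of $\delta_{j+1}W_i(\zeta)\xi$ and $\vartheta_i$ is uniform modulo $2\pi$, with the following property. Outside an event of probability $C\delta_j^{\kappa/3}$, the label at the entrance of $I_i$ is
\begin{equation}\label{induction}
z_i+O(\delta_j^{1+2\kappa}),\qquad\text{where }z_i=\zeta+\sum_{l=0}^{i-1}X_l+\delta_j\sum_{l=1}^iw_l(\zeta)\sin\vartheta_l .
\end{equation}

This holds for $i=0$. Suppose that it holds for $i$, and condition on the past. By the induction hypothesis and \eqref{shift}, the law of the label at the exit of $I_i$ is within $C\delta_j^{\kappa/3}$ of the law of $z_i+X_i+v$. Here $X_i$ is independent of the past, and $v$ is any vector of size $O(\delta_j^{1+2\kappa})$.

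If $i<d$, then by \eqref{kappa} we may take $v=\rho Uu_{i+1}(\zeta)$, where $\rho$ is the wavelength of the next lens, and average over an independent uniform $U\in[0,2\pi]$. We couple the exit label with this variable and apply \eqref{phase}. This gives \eqref{induction} for $i+1$, with
$$\vartheta_{i+1}=\Theta_{i+1}(z_i+X_i)/\rho+\pi/4+U \pmod{2\pi}.$$
This variable is uniform, and independent of the past and of $X_i$.

If $i=d$, we take $v=0$. The law of the final label is then within $C\delta_j^{\kappa/3}$ of the law of $\zeta+\sum_iX_i+\delta_jW(\zeta)\xi$, where $\xi=(\sin\vartheta_i)_i$ is independent of the $X_i$. Since $|\sum_iX_i|\leq C\delta_j^{1+\kappa}$, a last application of \eqref{shift} removes this sum.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PROPbox}]
Let $f_\omega$ be a device of level $0$ on $(b/3,2b/3)$, and let $f_*$ be the sum of its lenses. Assertion (i) follows from the bounds on lenses and slabs.

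Apply Lemma \ref{LEMcascade} to the whole device and to its first subdevice of level $k_0$. Let $\mathcal E$ be the sum of the two functions $\mathcal E_0$ and of $C\delta^K$, truncated at $1$. For $c_0$ small, assertion (ii) follows from the first application and \eqref{shift}.

A geodesic meets no perturbation before the first subdevice of level $k_0$. Outside a set of probability $C\delta_{k_0}$, the density of $\xi$ is at most $C\delta_{k_0}^{-d}$. So the inequality in (iii) holds for the label at the exit of that subdevice. The rest of the crossing is a measure-preserving injection which depends only on the other variables. This proves (iii).

For (iv), we show that a device of level $j$ can steer a label $\zeta$ to any $\zeta^+$ with $|\zeta^+-\zeta|\leq c\delta_j$, if each slab is replaced by one suitable function $\langle\omega_Q,b_Q\rangle$.

For $j=k$, use two cubes centered at $Y(t',\zeta)$ and $Y(t'',\zeta)$. Then \eqref{base} holds, and the image of $\Phi$ contains $[-1/2,1/2]^d$.

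For $j<k$, write $\zeta^+=\zeta+\delta_jW(\zeta)x$ with $x\in[-1,1]^d$. Let $z$ be the label at the entrance of $I_{i-1}$. Use the device on $I_{i-1}$ to move it to $z+\rho Uu_i(\zeta)$, where $U\in[0,2\pi)$ makes the argument of the sine in \eqref{phase} equal to $\arcsin x_i$ modulo $2\pi$. This is possible since $\rho=o(\delta_{j+1})$. After the last lens, the label is $\zeta^++O(\delta_j^{1+2\kappa})$, and the device on $I_d$ corrects the error.

Finally, let $f'$ be the sum of the functions that replace the slabs, and let $Z(\zeta,\zeta^+)$ be the union of the balls of radius $Cr$ about the points $(\bar t,y_T)$ used. These points are given by an explicit Borel rule.
\end{proof}

\section{Proof of Theorem \ref{THM}}\label{Sproof}

For $\lambda\in\R$, let $\Pi^f_\lambda$ be the orthogonal projection of $L^2(\mu_f)$ onto the space of functions $v$ with $v\circ\phi^f_t=e^{\ii\lambda t}v$ for all $t$. Write $\varphi_f=\varphi-\int\varphi\,d\mu_f$. The theorem will follow by a Baire argument from a statement about smooth metrics.

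\begin{proposition}\label{PROPdense}
Let $g$ be smooth, $\alpha<1/2$, $\epsilon>0$, and let $\varphi:UM\to\R^q$ be smooth. Each of the following properties holds for some smooth $f$ with $\|f\|_{C^{1,\alpha}}<\epsilon$:
\begin{itemize}
\item[(i)] $\|\Pi^f_\lambda\varphi_f\|_{L^2(\mu_f)}<\epsilon$ for all $\lambda\in\R$;
\item[(ii)] the average of $\varphi_f$ over some periodic orbit of $\phi^f$ has norm less than $\epsilon$.
\end{itemize}
\end{proposition}

\subsection{The return map}

Let $\ell$ be one twentieth of the injectivity radius of $g$. We regard the ball $\Sigma$ of a box as a set of unit vectors based on its face $t=0$. The following lemma is proved in Appendix \ref{Aboxes}.

\begin{lemma}\label{LEMboxes}
There are finitely many disjoint boxes $B_i$, with balls $\Sigma_i$, such that:
\begin{itemize}
\item[(a)] every orbit of $\phi^0$ meets some $\Sigma_i$ at a time in $(0,\ell)$;
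\item[(b)] during $[-5\ell,5\ell]$, a geodesic of $g$ with initial vector in $\Sigma_i$ meets $B_i$ only along its crossing from the face $t=0$ to the opposite face.
\end{itemize}
\end{lemma}

Apply Proposition \ref{PROPbox} independently in all the boxes, with $K=2d+20$ and with the same $\delta$ and $c_0$. Let $f_\omega$ be the sum of the resulting functions. From now on $\Sigma=\bigcup_i\Sigma_i$, and $\nu$ is the measure $dy\,dp$ on $\Sigma$, normalized to be a probability.

The flow of $g_{f_\omega}$ converges to that of $g$, uniformly on bounded time intervals. By (a), for small $\delta$ it has a first return map $F_\omega:\Sigma\to\Sigma$, with return time $\tau_\omega\in[c,2\ell]$. This map is a bijection which preserves $\nu$, and for every bounded Borel function $\varphi$,
\begin{equation}\label{suspension}
\int\varphi\,d\mu_{f_\omega}=\Bigl(\int\tau_\omega\,d\nu\Bigr)^{-1}\int_\Sigma\int_0^{\tau_\omega(x)}\varphi(\phi_t^{f_\omega}x)\,dt\,d\nu(x).
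\end{equation}
Let $F$ and $\tau$ be the corresponding objects for $g$. We have $F_\omega(x)\to F(x)$ and $\tau_\omega(x)\to\tau(x)$, uniformly in $\omega$, whenever the unperturbed orbit of $x$ avoids the sets $\partial\Sigma_i$. This is the case for almost every $x$.

We call the geodesic arc from $x$ to $F_\omega(x)$ a \emph{step}. Steps have the following properties.

\begin{itemize}
\item[(S1)] \emph{During $[-4\ell,4\ell]$, a perturbed geodesic starting in $\Sigma_i$ meets $B_i'$ only along its crossing of $B_i$.} This follows from (b), because $B_i'$ is a fixed compact subset of the interior of $B_i$. In particular, the remainder of a step after the crossing is determined by the exit label and by the variables of the other boxes.

\item[(S2)] \emph{Two consecutive steps never meet the same cell, even if they use different values of $\omega$.} Indeed, their union is $o(1)$-close to a minimizing geodesic of $g$, and their common endpoint is at distance at least $c$ from all cells.

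\item[(S3)] \emph{For every $\omega$ and every subset of some $B_i'$ of diameter at most $Cr$, the points $x$ whose step meets this subset have $\nu$-measure at most $Cr^m$.} Indeed, such a step spends a time at least $cr$ in a fixed ball of volume $Cr^n$, and we apply \eqref{suspension}.

\item[(S4)] \emph{For every Borel $h:\Sigma\to[0,1]$ and every $x\in\Sigma$,}
$$\E\,h(F_\omega x)\leq C\Lambda\int h\,d\nu+\mathcal E(x).$$
It suffices to treat the indicator function of a set $E$. Let $x\in\Sigma_i$, and fix the variables of the other boxes. Consider the metric perturbed in those boxes only. By invariance of its Liouville measure, the exit labels of $B_i$ whose orbits reach $E$ within time $2\ell$ have measure at most $C\nu(E)$. Now use (S1) and Proposition \ref{PROPbox} (iii).
\end{itemize}

\subsection{Comparison with a Markov chain}

Let $x_0$ have law $\nu$, and let $\omega,\omega_0,\omega_1,\dots$ be copies of the random parameter, all these variables being independent. The \emph{frozen} trajectory is the geodesic of $g_{f_\omega}$ issued from $x_0$, so that $x_{j+1}=F_\omega(x_j)$. In the \emph{refreshed} trajectory, step $j$ uses $\omega_j$, so that $x_{j+1}=F_{\omega_j}(x_j)$. In both cases every $x_j$ has law $\nu$.

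\begin{lemma}\label{LEMcoupling}
The laws of the first $T$ steps of the frozen and refreshed trajectories are at distance at most $CT^2\delta^K$.
\end{lemma}

\begin{proof}
Fix $x_0$ and pairwise disjoint families of cells $\mathcal C_0,\dots,\mathcal C_{T-1}$. Consider the event that, for each $j$, step $j$ meets exactly the cells of $\mathcal C_j$. A step is unchanged if we modify the variables of cells that it does not meet. So this event, and the trajectory on it, are the same functions of $(\omega|_{\mathcal C_j})_j$ in the frozen model as of $(\omega_j|_{\mathcal C_j})_j$ in the refreshed model. These two families of variables have the same law. Hence the two laws agree on trajectories in which no two steps share a cell.

It remains to bound the probability that steps $j<l$ of the refreshed trajectory share a cell. By (S2) we may assume $j\leq l-2$. Condition on $x_0,\omega_0,\dots,\omega_{l-2}$ and $\omega_l$, and let $n_j$ be the number of cells met by step $j$. By (S3), the values of $x_l$ for which step $l$ meets one of these cells have measure at most $Cn_jr^m$. By (S4), the conditional probability is at most $C\Lambda n_jr^m+\mathcal E(x_{l-1})$. Since there are $O(r^{-m})$ cells, (S3) also gives $\E n_j\leq C$. The probability is therefore at most $C\delta^K$, and we sum over $j$ and $l$.
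\end{proof}

\subsection{Removing eigenfunctions}

We prove Proposition \ref{PROPdense} (i). We may assume that $\int\varphi\,d\mu_0=0$, so that $\int\varphi\,d\mu_{f_\omega}=o(1)$. Set $N=\lceil\delta^{-3}\rceil$ and
$$V_{\omega,\lambda}\psi=e^{-\ii\lambda\tau_\omega}\,\psi\circ F_\omega,\qquad P_\lambda=\E V_{\omega,\lambda},\qquad S_{\omega,\lambda}=\frac1N\sum_{j=0}^{N-1}V_{\omega,\lambda}^j,$$
$$\psi_{\omega,\lambda}(x)=\int_0^{\tau_\omega(x)}e^{-\ii\lambda t}\varphi(\phi_t^{f_\omega}x)\,dt.$$
Let $V_\lambda$ and $\psi_\lambda$ be defined in the same way for $g$. Unless otherwise indicated, norms and scalar products are those of $L^2(\nu)$, and operators act componentwise. Uniformly in $\omega$ and for bounded $\lambda$, we have $\|\psi_{\omega,\lambda}-\psi_\lambda\|\to0$ and $V_{\omega,\lambda}\to V_\lambda$ strongly. As these operators are unitary, their adjoints converge strongly too. Moreover $\int\psi_0\,d\nu=0$.

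\begin{lemma}\label{LEMmean}
For every $R>0$, $\displaystyle\sup_{|\lambda|\leq R}\E\|S_{\omega,\lambda}\psi_\lambda\|^2\to0$ as $\delta\to0$.
\end{lemma}

\begin{proof}
Set
$$v=\frac2{N^2}\sum_{j=0}^{N-1}(N-j)P_\lambda^j\psi_\lambda .$$
Then $|v|\leq C$ and $|v-P_\lambda v|\leq C/N$. Expanding the square and using Lemma \ref{LEMcoupling}, we get
\begin{equation}\label{fejer}
\E\|S_{\omega,\lambda}\psi_\lambda\|^2\leq\operatorname{Re}\langle v,\psi_\lambda\rangle+o(1).
\end{equation}
Take any sequence $\delta\to0$ along which $\lambda\to\lambda_*$ and $v$ converges weakly to some $v_*$. It suffices to show that $v_*=0$ if $\lambda_*\neq0$, and that $v_*$ is constant if $\lambda_*=0$.

We have $\E\|V_{\omega,\lambda}v-v\|^2=2\operatorname{Re}\langle v-P_\lambda v,v\rangle\leq C/N$. Hence the function $h(x)=\E|V_{\omega,\lambda}v(x)-v(x)|$ satisfies
\begin{equation}\label{hsmall}
\int h\,d\nu=o(\delta).
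\end{equation}

Fix a box $B_i$, and consider a crossing from $\zeta=(y,p)\in\Sigma_i$ to a point $(b,y^+)$. By Proposition \ref{PROPbox} (i), it is $O(\delta)$-close in $C^1$ to the minimizing geodesic of $g$ with the same endpoints. So its $g$-length exceeds the $g$-distance $\Delta(y,y^+)$ between the endpoints by $O(\delta^2)$. As $\|f_\omega\|_{C^0}=o(\delta)$, its $g_{f_\omega}$-length is $\Delta(y,y^+)+o(\delta)$. Also $\partial_y\Delta(y,y^+)=-p+O(\delta)$. Consequently, if a second crossing starts at $\zeta'=(y',p')$ with $|\zeta'-\zeta|\leq c_0\delta$ and has the same exit label, its length minus that of the first is
\begin{equation}\label{delay}
-\langle p,y'-y\rangle+o(\delta).
\end{equation}

Suppose that $\mathcal E(\zeta)+\mathcal E(\zeta')\leq1/4$. By Proposition \ref{PROPbox} (ii), we can couple two copies $\omega,\omega'$ of the parameter, equal in the other boxes, so that $G_\omega(\zeta)=G_{\omega'}(\zeta')$ with probability at least $1/4$. On this event, (S1) and \eqref{delay} give
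$$V_{\omega',\lambda}v(\zeta')=e^{\ii\lambda\langle p,y'-y\rangle}\,V_{\omega,\lambda}v(\zeta)+o(\delta).$$
Integrating over the event, we obtain
$$\bigl|v(\zeta')-e^{\ii\lambda\langle p,y'-y\rangle}v(\zeta)\bigr|\leq4h(\zeta)+4h(\zeta')+o(\delta).$$
Now take $\zeta'=\zeta+c_0\delta a$, where $a$ is a coordinate vector. The excluded labels $\zeta$ have measure $O(\delta^K)$. Divide by $c_0\delta$, integrate against a test function, and use \eqref{hsmall}. In the sense of distributions on $\Sigma_i$, we get
$$\partial_{p_l}v_*=0,\qquad\partial_{y_l}v_*=\ii\lambda_*p_lv_*\qquad(l=1,\dots,m).$$
Applying $\partial_{p_l}$ to the second equation gives $\lambda_*v_*=0$. This settles the case $\lambda_*\neq0$.

If $\lambda_*=0$, then $v_*$ equals a constant $v_i$ on each $\Sigma_i$. Since $P_\lambda^*\to V_0^*$ strongly and $v-P_\lambda v\to0$, we also have $v_*\circ F=v_*$ almost everywhere. If an orbit of $\phi^0$ meets both $\Sigma_i$ and $\Sigma_j$, then so do all nearby orbits, and therefore $v_i=v_j$. Assign to each point of $UM$ the constant of any $\Sigma_i$ that its orbit meets. By Lemma \ref{LEMboxes} (a), this defines a locally constant function on $UM$. As $n\geq2$, the manifold $UM$ is connected, so $v_*$ is constant.
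\end{proof}

We next move the supremum inside the expectation. Let $X_\lambda(\omega)=\|S_{\omega,\lambda}\psi_\lambda\|^2$. By (S3), changing one variable $\omega_Q$ affects the first $N$ steps only for a set of initial points of measure at most $CNr^m$. So it changes $X_\lambda$ by at most $CNr^m$.

The Efron--Stein inequality \cite[Corollary 3.2]{blm} says that if a function of independent variables changes by at most $a_i$ when its $i$-th variable changes, then its variance is at most $\frac14\sum a_i^2$. Thus $\operatorname{Var}X_\lambda\leq CN^2r^m$. Moreover, $X_\lambda$ is $CN$-Lipschitz in $\lambda$. Using a net of mesh $N^{-2}$ in $[-R,R]$, we get
\begin{equation}\label{supinside}
\E\sup_{|\lambda|\leq R}X_\lambda\leq\sup_{|\lambda|\leq R}\E X_\lambda+C/N+C(RN^4r^m)^{1/2}\longrightarrow0 .
\end{equation}

Let $v=\Pi_\lambda^{f_\omega}\varphi$. It is the almost everywhere limit of the averages $\frac1T\int_0^Te^{-\ii\lambda t}\varphi\circ\phi_t^{f_\omega}dt$. So it is bounded by $\|\varphi\|_{C^0}$, and it has a restriction to $\Sigma$ which is fixed by $V_{\omega,\lambda}$. By \eqref{suspension}, for $|\lambda|\leq R$,
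$$\|v\|^2_{L^2(\mu_{f_\omega})}\leq C|\langle\psi_{\omega,\lambda},v\rangle|=C|\langle S_{\omega,\lambda}\psi_{\omega,\lambda},v\rangle|\leq CX_\lambda(\omega)^{1/2}+o(1).$$
For $|\lambda|>R$, the function $\ii\lambda v$ is the projection of the derivative of $\varphi$ along the flow, so $\|v\|_{L^2(\mu_{f_\omega})}\leq C/R$. We choose $R$ large, then $\delta$ small, and then $\omega$ according to \eqref{supinside}. This proves Proposition \ref{PROPdense} (i).

\subsection{Closing a typical orbit}

We prove Proposition \ref{PROPdense} (ii). Let $L=\lceil\delta^{-d-1}\rceil$ and fix $\eta>0$. Consider the frozen trajectory, and let $\zeta^+=G_\omega(x_0)$ be the exit label of its first crossing. We claim that for small $\delta$ the following four events can occur together:
\begin{itemize}
\item[(1)] $|\zeta^+-x_0|\leq c_0\delta$;
\item[(2)] for some $l\in\{N,2N,\dots,LN\}$, the points $x_0$ and $x_l$ lie in the same $\Sigma_i$, and $|x_l-x_0|\leq c_0\delta$;
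\item[(3)] $|\sum_{j<l}\psi_{\omega,0}(x_j)|\leq\eta l$ for every positive multiple $l$ of $N$;
\item[(4)] for every $l\leq LN$ such that $Z(x_l,\zeta^+)$ is defined, the steps $2,\dots,l-2$ avoid this set.
\end{itemize}

By Proposition \ref{PROPbox} (ii), event (1) has probability at least $c$. We show that each of the others has probability $1-o(1)$.

For (2), partition the $\Sigma_i$ into $O(\delta^{-d})$ pieces of diameter at most $c_0\delta$. The points of one piece which do not return to it within $L$ iterates of $F_\omega^N$ form a set with $L$ disjoint images, hence of measure at most $1/L$. So (2) fails with probability $O(\delta)$.

For (3), Lemma \ref{LEMmean} gives $\E\int|S_{\omega,0}\psi_{\omega,0}|\,d\nu=o(1)$. Apply the maximal ergodic inequality to the map $F_\omega^N$ and the function $|S_{\omega,0}\psi_{\omega,0}|$.

For (4), we may use the refreshed trajectory, by Lemma \ref{LEMcoupling} and because $(LN)^2\delta^K\to0$. Fix $2\leq j\leq l-2$, and set
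$$a(x_j,\omega_j,\zeta^+)=\nu\{x:\ Z(x,\zeta^+)\text{ is defined and meets step }j\}.$$
By (S3) and Fubini's theorem, $\int a(\cdot,\omega_j,\zeta^+)\,d\nu\leq Cr^m$. We apply (S4) first to the variable $\omega_{l-1}$ and then to $\omega_{j-1}$. The probability that step $j$ meets $Z(x_l,\zeta^+)$ is at most
$$C\delta^K+\E\min\{1,C\Lambda a\}\leq C\delta^K+C\Lambda^2r^m\leq C\delta^K.$$
Summing over $j$ and $l$ proves the claim.

Fix $x_0,\omega$ satisfying (1)--(4), and $l$ as in (2). Then $|\zeta^+-x_l|\leq2c_0\delta$, so Proposition \ref{PROPbox} (iv) provides $Z=Z(x_l,\zeta^+)$ and $f'$. Let $f$ be obtained from $f_\omega$ by setting $\omega_Q=0$ for the cells contained in $Z$, and adding $f'$. Then $\|f\|_{C^{1,\alpha}}=o(1)$, and $f-f_\omega$ is supported in $Z$.

The geodesic of $g_f$ issued from $x_l$ crosses the box and exits with label $\zeta^+$. From there to $x_l$, the old trajectory avoids $Z$. This follows from (S1) for the remainder of step $0$ and for the steps $1$ and $l-1$, and from (4) for the other steps. So the new geodesic is closed. Its length is at least $cl$, and by (3) the integral of $\varphi$ along it has norm at most $\eta l+C$. Since $l\geq N$ and $\int\varphi\,d\mu_f=o(1)$, taking $\eta$ and then $\delta$ small completes the proof of Proposition \ref{PROPdense}.

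Corollary \ref{COR} follows by taking for the components of $\varphi$ nonzero nonnegative functions, one supported in each ball of a sufficiently fine cover of $UM$.

\subsection{Conclusion}

The geodesic vector field of $g_f$ depends continuously, in the uniform norm, on $f\in\mathcal F^\alpha$. For $T\in\mathbb N$, let $D_T(f)$ be the largest distance reached during $[-T,T]$ by two integral curves with the same initial point. By the Arzel\`a--Ascoli theorem, $D_T$ is upper semicontinuous. It vanishes when $f$ is smooth. Hence the set $\mathcal U$ of those $f$ for which $g_f$ is deterministic is a dense $G_\delta$.

The same compactness argument shows that $\phi^f_t(v)$ is continuous in $(f,t,v)\in\mathcal U\times\R\times UM$. Approximating $f$ by smooth functions, we see that $\phi^f$ preserves $\mu_f$. This gives assertion (i) of the theorem.

Let $(\varphi_j)$ be a sequence of smooth real functions which is dense in $C^0(UM)$. For $\varphi$ in this sequence and $f\in\mathcal U$, set
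$$\mathcal W_\varphi(f)=\inf_{T>0}\iint\Bigl|\frac1T\int_0^T\varphi_f(\phi_t^fv)\,\varphi_f(\phi_t^fv')\,dt\Bigr|^2d\mu_f(v)\,d\mu_f(v').$$
This function is upper semicontinuous on $\mathcal U$. By the mean ergodic theorem and Wiener's lemma,
$$\mathcal W_\varphi(f)=\sum_\lambda\|\Pi^f_\lambda\varphi_f\|^4\leq\|\varphi_f\|^2\sup_\lambda\|\Pi_\lambda^f\varphi_f\|^2,$$
with norms in $L^2(\mu_f)$. Apply Proposition \ref{PROPdense} (i) to the metrics $g_{f_0}$ with $f_0$ smooth. It shows that the open set $\{\mathcal W_\varphi<1/q\}$ is dense in $\mathcal U$ for every integer $q\geq1$. On the intersection of all these sets, the only eigenfunctions of the flow are the constants. This is assertion (ii).

Let $\mathcal O_q$ be the set of $f\in\mathcal U$ having a periodic orbit on which the averages of $\varphi_1,\dots,\varphi_q$ differ from their $\mu_f$-integrals by less than $1/q$. By Proposition \ref{PROPdense} (ii), the smooth elements of $\mathcal O_q$ are dense. Take one of them, with its prime closed geodesic $\gamma$.

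Add to $f$ the function $s\chi\operatorname{dist}(\cdot,\gamma)^2$, where $\chi\geq0$ is a bump function near a simple point of $\gamma$. The curve $\gamma$ remains a geodesic, and its index form on normal fields increases by a positive multiple of $s\int_\gamma\chi|J|^2$. An eigenfield cannot vanish on an arc, so the eigenvalues increase strictly with $s$. Hence $\gamma$ is nondegenerate for small $s>0$, and it gives a fixed point of nonzero index of a local Poincar\'e map. For nearby elements of $\mathcal U$ this map is continuous and uniformly close, so it has a fixed point nearby (compare \cite{bt}). Thus $\mathcal O_q$ has dense interior in $\mathcal U$. Intersecting these interiors gives assertion (iii).

The same argument applies to $\mathcal M^\alpha$. This is an open subset of a Banach space, smooth metrics are dense in it, and Proposition \ref{PROPdense} holds for each of them. \qed

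\appendix

\section{Proofs of Lemmas \ref{LEMlens} and \ref{LEMboxes}}

\subsection{Proof of Lemma \ref{LEMlens}}\label{Alens}

We use van der Corput's estimates \cite[Chapter VIII]{stein}. If $\theta''\geq1$ on a subinterval of $J$, then the integral over that subinterval satisfies
\begin{equation}\label{vdc}
\Bigl|\int a(t)e^{\ii\theta(t)/\rho}dt\Bigr|\leq C\|a\|_{C^1}\min\Bigl\{\rho^{1/2},\frac{\rho}{\inf|\theta'|}\Bigr\}.
\end{equation}
Let $z(t)$ be the label of the perturbed geodesic, $y(t)=Y(t,z(t))$ its position, and $\theta(t)=S(t,y(t))$. By \eqref{label},
\begin{equation}\label{lensode}
\dot z=-\rho^\beta\chi(t)A(t,z)e_l\sin(\theta(t)/\rho)+O(\rho^{1+\beta}).
\end{equation}
In particular $\dot z=O(\rho^\beta)$. So $z$ stays in $\Sigma'$, and the amplitude $\chi(t)A(t,z(t))e_l$ is bounded in $C^1$.

By \eqref{ham}, $\dot y$ is a smooth function of $(t,z,f)$, equal to $\partial_tY(t,z)$ when $f=0$. Hence
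\begin{equation}\label{thetader}
\theta'(t)=\partial_t\sigma(t,\zeta)+O\bigl(|z(t)-\zeta|+\rho^{1+\beta}\bigr),\qquad\theta''(t)=\partial_t^2\sigma(t,\zeta)+O(\rho^\beta)\geq1 .
\end{equation}
Now \eqref{vdc} and \eqref{lensode} give $|z(t)-\zeta|\leq Cs$, which is the first assertion.

Since $s=o(\rho^{1/2})$, it follows from \eqref{thetader} that $|\theta'(t)|\geq|t-t_*|$ whenever $|t-t_*|\geq\rho^{1/2}$. Using \eqref{vdc} again, we get
$$|z(t)-\zeta|\leq\frac{C\rho^{1+\beta}}{t_*-t}\qquad\text{for }t\leq t_*-\rho^{1/2}.$$
Set $h=\rho^{1/2-\beta/3}$. We integrate \eqref{thetader} from the left end of $J$, where $\theta=\sigma(\cdot,\zeta)$. For $t\leq t_*+h$ this gives
$$|\theta(t)-\sigma(t,\zeta)|\leq C\rho^{1+\beta}|\log\rho|+Csh\leq C\rho^{1+2\beta/3}.$$

We compare the integral of \eqref{lensode} over $J$ with
\begin{equation}\label{frozenint}
-\rho^\beta\int_J\chi(t)A(t,\zeta)e_l\sin\bigl(\sigma(t,\zeta)/\rho\bigr)\,dt .
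\end{equation}
By \eqref{vdc}, the region $|t-t_*|\geq h$ contributes $O(\rho^{1+\beta}/h)=O(s\rho^{\beta/3})$ to each. On $|t-t_*|\leq h$, the two integrals differ by at most
$$C\rho^\beta h\,(\rho^{2\beta/3}+s)+C\rho^{1+\beta}\leq Cs\rho^{\beta/3}.$$
Finally, by the stationary phase formula, \eqref{frozenint} equals
$$s\,w(\zeta)\sin\bigl(\Theta(\zeta)/\rho+\pi/4\bigr)+O(s\rho^{1/2}).$$
This proves the lemma. \qed

\subsection{Proof of Lemma \ref{LEMboxes}}\label{Aboxes}

Given $v\in UM$, take Fermi coordinates $(t,y)$ for a small hypersurface orthogonal to $v$. There are $a>0$ and a compact neighborhood $\mathcal K$ of $v$ with the following property. Every geodesic with initial vector in $\mathcal K$ contains an arc, run during $(0,\ell)$, which goes in this chart from the level $a$ to the level $2a$, transversally to the levels. Such an arc is minimizing, so its diameter is at least $a$. Cover $UM$ by finitely many such sets $\mathcal K_1,\dots,\mathcal K_q$, and let $a_0$ be the smallest of the corresponding numbers $a$.

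We first choose the bottom faces of the boxes, as disjoint closed discs of diameter less than $a_0$. Suppose that this has been done for $\mathcal K_1,\dots,\mathcal K_{j-1}$, and let $v\in\mathcal K_j$. The arc of $v$ is connected and has diameter at least $a_0$, so the previous discs do not cover it. Pick a point of the arc outside them, at some level $t_v$, and let $\zeta_v=(y,p)$ be the data of the arc there.

Geodesic segments of length $10\ell$ are embedded. We can therefore choose a neighborhood $O_v$ of this point, of diameter less than $a_0$ and disjoint from the previous discs, a ball $D_v$ about $y$, balls $\Sigma_v\Subset\Sigma_v'$ about $\zeta_v$, and a neighborhood $\mathcal V_v$ of $v$, such that for every level $t$ close to $t_v$:
\begin{itemize}
\item the disc $\{t\}\times\overline{D_v}$ lies in $O_v$, and the data in $\Sigma_v'$ define unit vectors based in its interior and transverse to it;
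\item the geodesics issued from $\mathcal V_v$ cross the level $t$ during $(0,\ell)$ with data in $\Sigma_v$;
\item during $[-5\ell,5\ell]$, a geodesic starting at level $t$ with data in $\Sigma'_v$ meets $O_v$ only along an arc on which the first coordinate increases.
\end{itemize}
Cover $\mathcal K_j$ by finitely many of the $\mathcal V_v$, and choose distinct levels for them. The new discs are then disjoint from each other and from the previous ones.

When all the discs have been chosen, we translate the coordinate $t$ in each chart, and thicken each disc to $[0,b]\times\overline{D_v}$. For small $b$, these sets are disjoint, lie in their respective $O_v$, and satisfy (A). The second condition above gives (a), and the third gives (b). \qed

\end{document}
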